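\documentclass[10pt,letterpaper]{article}
\usepackage[letterpaper,left=1in,right=1in,top=1.5in,bottom=1.5in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,microtype}
\usepackage[colorlinks]{hyperref}

\newcommand{\bF}{\mathbf{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\Oscr}{\mathcal{O}}
\newcommand{\Pscr}{\mathcal{P}}
\newcommand{\Xscr}{\mathcal{X}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\iso}{\cong}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SB}{SB}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\inv}{inv}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
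\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{namedtheorem}{Theorem}
\renewcommand{\thenamedtheorem}{\Alph{namedtheorem}}
\newtheorem{namedcorollary}[namedtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{namedexample}{Example}

\title{Splitting Brauer classes by genus $1$ curves over $p$-adic function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent
Let $F$ be the function field of a $p$-adic curve and let $n$ be prime to
$210p$. We determine exactly when every class in $\Br(F)[n]$ is split by a
genus $1$ curve. For $F=\bQ_2(t)$ and $n$ prime, this happens if and only if
$n$ is a Wieferich prime. We also show that, in characteristic $0$, Albert's
cyclicity problem is equivalent to the existence of elliptic normal curves in
Severi--Brauer varieties of squarefree degree over large fields.
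\end{abstract}

\section{Introduction}

Say that a class $\alpha\in\Br(F)$ is split by a genus $1$ curve if it vanishes
in $\Br(F(C))$ for some smooth projective geometrically connected curve $C/F$
of genus $1$. Clark and Saltman asked whether every Brauer class has this
property.

It holds in index at most $5$ by de Jong and Ho~\cite{dejong-ho}. Antieau and
Auel~\cite{aa} used the modular curve $X_1(7)$ to treat index $7$ over global
fields, and Antieau, Auel, and Scavia~\cite{aas} have since treated all classes
over number fields. In general the answer is negative: Reichstein and
Scavia~\cite{rs} found counterexamples over iterated Laurent series fields in
twelve or more variables. So one wants to know for which fields, and for which
classes, the answer is positive. After global fields, the natural case to
consider is that of function fields of $p$-adic curves, where the index of a
class can be the square of its period~\cite{saltman-div}. Here is what happens
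for the projective line and prime period.

\begin{theorem*}
Let $\ell\geq 11$ be a prime different from $p$. Every class in
$\Br(\bQ_p(t))[\ell]$ is split by a genus $1$ curve if and only if
$$p\equiv 1\pmod{\ell}\qquad\text{or}\qquad p^{\ell-1}\equiv 1\pmod{\ell^2}.$$
\end{theorem*}

Our main theorem allows arbitrary curves and composite periods. We call a
Brauer \emph{class} cyclic if it is split by a cyclic field extension, of any
degree. For an \emph{algebra} of degree $N$, cyclic has its usual meaning: the
algebra is split by a cyclic extension of degree dividing $N$.

\begin{namedtheorem}\label{thm:a}
Let $F$ be the function field of a smooth projective curve $X$ over a finite
extension $k$ of $\bQ_p$. For a closed point $x\in X$, let $q_x$ be the order
of the residue field of the local field $k(x)$. Let $n$ be prime to $2p$, and
consider the following conditions.
\begin{enumerate}
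\item[{\rm (1)}] Every class in $\Br(F)[n]$ is split by a genus $1$ curve.
\item[{\rm (2)}] Every class in $\Br(F)[n]$ is cyclic.
\item[{\rm (3)}] For every closed point $x\in X$ and every prime power $\ell^r$
exactly dividing $n$,
$$q_x\equiv 1\pmod{\ell^r}\qquad\text{or}\qquad
q_x^{\ell-1}\equiv 1\pmod{\ell^{2r}}.$$
\end{enumerate}
Then {\rm (2)} and {\rm (3)} are equivalent and imply {\rm (1)}. If $n$ is also
prime to $3\cdot5\cdot7$, all three are equivalent.
\end{namedtheorem}

The primes $3$, $5$, and $7$ are set apart because $X_1(\ell)$ has genus $0$ for
them. For larger $\ell$, the modular curve restricts the reduction of the
Jacobian of a splitting curve enough for us to use an obstruction coming from
the divisibility of characters. Obstructions of this kind go back to Brussel's
noncrossed products~\cite{brussel}; see~\cite{bmt} for $p$-adic curves. For the
positive direction we follow Saltman~\cite{saltman-div,saltman-cyc} in
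splitting ramification on a regular model, and we assemble the cyclic extension
by the patching method of Harbater, Hartmann, and Krashen~\cite{hhk}, as is
done for other purposes in~\cite{pps}. Brussel, McKinnie, and
Tengan~\cite{bmt-length} showed that a class in $\Br(F)[n]$ is a sum of two
cyclic classes of degree $n$. Theorem~\ref{thm:a} says when a single cyclic
class, of larger degree, always suffices.

To get from cyclic classes to curves we smooth Artin's polygon. Following
\cite{aas}, a twisted elliptic normal curve in a Severi--Brauer variety is a
genus $1$ curve which is geometrically embedded by a complete linear system. A
field is large if every smooth connected variety with a rational point has a
dense set of them. Examples are $p$-adic fields and Laurent series fields.

\begin{namedtheorem}\label{thm:b}
Let $F$ be a field of characteristic $0$ which is either large or the function
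field of a curve over a large field. If $A$ is a cyclic $F$-algebra of degree
at least $3$, then $\SB(A)$ contains a twisted elliptic normal curve. In
particular, every cyclic class in $\Br(F)$ is split by a genus $1$ curve.
\end{namedtheorem}

For large fields this is folklore; see~\cite{aas}. Our only addition is to
observe that a theorem of Hu~\cite{hu} extends it to function fields.

The counterexamples in~\cite{rs} and in Theorem~\ref{thm:a} all have index
divisible by a square. Our local analysis explains why squarefree index is
harder: it contains Albert's problem of whether division algebras of prime
degree are cyclic. A link with cyclicity was known when the Jacobian is fixed
and defined over an algebraically closed subfield, by \cite[Thm.~C]{aa} and
Mackall--Rekuski~\cite{mr}. Nothing is assumed about the Jacobian below.

\begin{namedtheorem}\label{thm:c}
For fields of characteristic $0$, the following are equivalent.
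\begin{enumerate}
\item[{\rm (a)}] Every central division algebra of prime degree is cyclic.
\item[{\rm (b)}] For every central simple algebra $A$ of squarefree degree at
least $3$ over a large field, $\SB(A)$ contains a twisted elliptic normal curve.
\end{enumerate}
The following are also equivalent.
\begin{enumerate}
\item[{\rm (a$'$)}] Every Brauer class of prime index is cyclic.
\item[{\rm (b$'$)}] Every Brauer class of squarefree index over a large field is
split by a genus $1$ curve.
\end{enumerate}
\end{namedtheorem}

Known cyclicity theorems can be fed into Theorem~\ref{thm:b}.

\begin{namedcorollary}\label{cor:d}
Over the function field of a $p$-adic curve, every Brauer class of squarefree
index prime to $p$ is split by a genus $1$ curve. Over any field as in
Theorem~\ref{thm:b}, so is every class of index dividing $30$.
\end{namedcorollary}

\begin{proof}
A class is cyclic if its primary components are. In the first case they are
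cyclic by Saltman~\cite{saltman-cyc}. In the second they are cyclic by
Wedderburn's theorem in degree $3$ and that of Belmans and Van den
Bergh~\cite{bvdb} in degree $5$.
\end{proof}

Here are some instances of Theorem~\ref{thm:a}.

\begin{namedexample}
For a prime $\ell\geq11$, all of $\Br(\bQ_2(t))[\ell]$ is split by genus $1$
curves if and only if $2^{\ell-1}\equiv1\pmod{\ell^2}$. The only known such
primes are $1093$ and $3511$. Over $\bQ_3(t)$ the answer is positive for
$\ell=11$, since $3^5=1+2\cdot 11^2$, and negative for $\ell=13$.
\end{namedexample}

\begin{namedexample}
If $n$ is prime to $2p$ and $k$ contains the $n$th roots of unity, then every
class of period $n$ over the function field of any curve over $k$ is cyclic and
is split by a genus $1$ curve. This includes the classes of index $n^2$.
\end{namedexample}

\begin{namedexample}
For fixed $F$ and $\ell\geq11$ with $\ell\neq p$, condition (3) fails for
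$n=\ell^r$ once $r$ is large. So the question of Clark and Saltman has a
negative answer over the function field of every $p$-adic curve.
\end{namedexample}

We do not settle the question for cyclic classes, or for classes of prime
index, over arbitrary fields. In Theorem~\ref{thm:a}, we do not treat $n$
divisible by $2$ or $p$, and we do not decide (1) when (3) fails only at
$\ell=3,5,7$.

\paragraph{Outline.} Section~\ref{sec:background} fixes notation and collects
facts about characters and patching. Its main result is
Proposition~\ref{prop:local}, which describes the Brauer classes split by a
genus $1$ curve over a complete field. Section~\ref{sec:proofs} contains the
proofs. The cyclic splitting fields are built in Section~\ref{subsec:cyclic},
and the obstruction is in Section~\ref{subsec:obstruction}.

\section{Characters and ramification}\label{sec:background}

Throughout, $\ell$ is an odd prime, invertible in all fields and residue fields
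under consideration.

\subsection{Characters and residues}

A character of a field $K$ is an element $\psi\in\H^1(K,\bQ/\bZ)$. It defines a
cyclic extension $K(\psi)$ and, for $u\in K^\times$, a class
$(\psi,u)\in\Br(K)$. We say that $\psi$ splits $\alpha$ if $K(\psi)$ does. This
holds if and only if $\alpha=(\psi,u)$ for some $u$. If a multiple of $\psi$
splits $\alpha$, then so does $\psi$.

Let $W(K)=\H^0(K,\bQ_\ell/\bZ_\ell(-1))$. This group has an element of order
$\ell^j$ if and only if $\mu_{\ell^j}\subset K$. For $e\in W(K)$ and
$u\in K^\times$, Kummer theory gives a character $e\cup u$. Since $\ell$ is
odd, the Steinberg relations read
$$(e\cup u,1-u)=0,\qquad (e\cup u,u)=0,\qquad (e\cup u,v)=-(e\cup v,u).$$
Applying them to $u/(u+v)$ and $v/(u+v)$ gives
\begin{equation}\label{eq:sum}
(e\cup u,v)=(e\cup(u+v),v/u)\qquad\text{if }u+v\neq0.
\end{equation}

Let $K$ be complete for a discrete valuation, with uniformizer $\pi$ and
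residue field $\kappa$. We identify classes over $\kappa$ with their unramified
lifts to $K$. Then $W(K)=W(\kappa)$, and every $\ell$-primary character and
Brauer class of $K$ can be written uniquely as
$$\psi=\psi_0+e\cup\pi,\qquad\alpha=\beta+(\chi,\pi),$$
with $\psi_0,e,\beta,\chi$ defined over $\kappa$; see~\cite[Chaps.~6--7]{gs}. We
call $e$ the \textbf{ramification} of $\psi$ and $\chi=\partial\alpha$ the
\textbf{residue} of $\alpha$. Neither depends on $\pi$.

\subsection{Characters with prescribed local behavior}

\begin{lemma}\label{lem:gw}
Let $n$ be a power of $\ell$.
\begin{enumerate}
\item[{\rm (i)}] For any field $K$ and any finite set $S$ of discrete
valuations of $K$, the restriction map
$\H^1(K,\bZ/n)\to\prod_{v\in S}\H^1(K_v,\bZ/n)$ is surjective.
\item[{\rm (ii)}] A character of a global function field $\kappa$ which is
divisible by $n$ over every completion is divisible by $n$.
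\item[{\rm (iii)}] Let $L/\kappa$ be a finite Galois extension of global
function fields, let $S$ be a nonempty finite set of places of $\kappa$, and let
$\varphi_v$ be an $\ell$-primary character of $\kappa_v$ for each $v\in S$.
There is an $\ell$-primary character of $\kappa$ which restricts to the
$\varphi_v$ and whose ramified places outside $S$ split completely in $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is due to Saltman~\cite[\S5]{saltman-generic}. Part (ii) is the Hasse
principle for $\H^2(\kappa,\bZ/n)$; see~\cite[Chap.~IX, \S1]{nsw}.

For (iii), let $N_0$ be a power of $\ell$ killing the $\varphi_v$, and put
$N=N_0\cdot\#\mu_{\ell^\infty}(L)$. Let $\Sigma$ be the set of places outside
$S$ which split completely in $L$. Suppose that $d\in\kappa^\times$ is an $N$th
power at every place of $\Sigma$. Then it is an $N$th power at a set of places
of $L$ of density $1$, hence in $L(\mu_N)$ by Chebotarev's theorem. Since $\ell$
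is odd, $\H^1(\Gal(L(\mu_N)/L),\mu_N)=0$, so $d=g^N$ with $g\in L$. For
$\sigma\in\Gal(L/\kappa)$ we have $\sigma(g)/g\in\mu_{\ell^\infty}(L)$. Thus
$g^{N/N_0}\in\kappa$, and $d$ is an $N_0$th power in $\kappa$.

The classes in $\kappa^\times/\kappa^{\times N}$ with valuation divisible by $N$
outside a finite set $T$ form a finite group $D_T$. Choose a finite set
$\Sigma_0\subset\Sigma$ such that every element of $D_S$ which is locally
trivial on $\Sigma_0$ is locally trivial on $\Sigma$. By the previous
paragraph, the functional $d\mapsto\sum_{v\in S}\inv_v(\varphi_v,d)$ on
$D_{S\cup\Sigma_0}$ vanishes on the classes which are locally trivial on
$\Sigma_0$. By local duality there are therefore
$\varphi_v\in\H^1(\kappa_v,\bZ/N)$, for $v\in\Sigma_0$, such that
$\sum_{v\in S\cup\Sigma_0}\inv_v(\varphi_v,d)=0$ for all
$d\in D_{S\cup\Sigma_0}$. By the Poitou--Tate
sequence~\cite[Chap.~VIII, \S6]{nsw}, the $\varphi_v$ come from a global
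character unramified outside $S\cup\Sigma_0$.
\end{proof}

\subsection{Genus $1$ curves over complete fields}

For an elliptic curve $E$, the Weil pairing $\omega_N$ on $E[N]$ induces a
symmetric pairing $[-,-]_N$ from $\H^1(K,E[N])$ to $\Br(K)$. The next lemma
restates the obstruction theory of O'Neil and Zarhin.

\begin{lemma}\label{lem:ob}
Let $K$ have characteristic $0$, and let $\alpha\in\Br(K)$ be an $\ell$-primary
class split by a genus $1$ curve $C$ with Jacobian $E$. Then $\alpha=c[Y,Y]_N$
for a power $N$ of $\ell$, a class $Y\in\H^1(K,E[N])$, and an integer $c$ prime
to $\ell$.
\end{lemma}

\begin{proof}
The class $\alpha$ is the obstruction to representing some point of
$\Pic_{C/K}(K)$ by a line bundle. Adding a multiple of a closed point, we may
assume that this point has degree $M\geq3$. Together with $C$ it is a twist of
$(E,\Oscr(M0_E))$ by a class $Z\in\H^1(K,E[M])$, and $\alpha=\pm Ob(Z)$, where
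$Ob$ is the period-index obstruction map~\cite{oneil}. This map is quadratic
with bilinear form $[-,-]_M$; see \cite{zarhin} and \cite[\S2.4]{aa}. So
$2\alpha=\pm[Z,Z]_M$. Take $\ell$-primary components.
\end{proof}

Now let $K$ be complete for a discrete valuation, of characteristic $0$, with
uniformizer $\pi$ and perfect residue field $\kappa$. If $E_0$ is an elliptic
curve over $\kappa$ and $T\in\Hom_\kappa(\mu_N,E_0)$, define
$T^\vee\colon E_0[N]\to\bZ/N\subset\bQ/\bZ$ by
$\omega_N(z,T(\zeta))=\zeta^{T^\vee(z)}$. Since $\omega_N$ is alternating,
$T^\vee\circ T=0$. Let $N$ be a power of $\ell$, and view $E_0[N]$ as an
unramified Galois module over $K$. Every $Y\in\H^1(K,E_0[N])$ has the form
$Y_0+T(\pi)$, where $Y_0\in\H^1(\kappa,E_0[N])$ and $T(\pi)$ is the image of
$\pi\in\H^1(K,\mu_N)$ under some $T\in\Hom_\kappa(\mu_N,E_0)$. By bilinearity,
\begin{equation}\label{eq:square}
[Y,Y]_N=[Y_0,Y_0]_N+2(T^\vee Y_0,\pi)
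\qquad\text{and}\qquad T^\vee Y=T^\vee Y_0.
\end{equation}
These formulas do not use the characteristic of $K$.

\begin{proposition}\label{prop:local}
Let $\ell\geq5$, and let $\alpha=\beta+(\chi,\pi)$ be an $\ell$-primary class
with $\chi\neq0$. Suppose that $\alpha$ is split by a genus $1$ curve $C$ with
Jacobian $E$. Then one of the following holds.
\begin{enumerate}
\item[{\rm (i)}] $E$ has split multiplicative reduction, and $C$ has a point
over a cyclic extension of $K$ whose degree is the period of $C$. In
particular, $\alpha$ is cyclic.
\item[{\rm (ii)}] $E$ has nonsplit multiplicative reduction, and
$\kappa'=\kappa(\mu_\ell)$ is quadratic over $\kappa$, with involution $\sigma$.
Over $\kappa'$ we have $\beta=(\psi_0,u)$ and $\chi=-e\cup u$, where
$e\in W(\kappa')$, the character $\psi_0$ is $\ell$-primary,
$\sigma\psi_0=-\psi_0$, and $\sigma u=u^{-1}$.
\item[{\rm (iii)}] $E$ has good reduction $E_0$, and $\mu_\ell$ embeds in
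$E_0$. We have $\beta=c[Y_0,Y_0]_N$ and $\chi=T^\vee Y_0$ for a power $N$ of
$\ell$, an integer $c$, a class $Y_0\in\H^1(\kappa,E_0[N])$, and some
$T\in\Hom_\kappa(\mu_N,E_0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We refer to~\cite[Chaps.~IV--V]{silverman} for N\'eron models and Tate curves.
Take $N$, $Y$, and $c$ as in Lemma~\ref{lem:ob}.

Suppose that $E$ has additive reduction, and let $I$ be the inertia group. The
component group has order at most $4$, so $E[N]^I=0$. Wild inertia has order
prime to $\ell$ and tame inertia is procyclic, so $\H^1(I,E[N])$ has the same
order as $E[N]^I$. Thus $\H^1(K,E[N])=0$ and $\alpha=0$, a contradiction.

If $E$ has good reduction, then \eqref{eq:square} gives the formulas in (iii),
after replacing $T$ by $2cT$. Since $\chi\neq0$, we have $T\neq0$, and the image
of $T$ contains a copy of $\mu_\ell$.

If $E$ has split multiplicative reduction, we argue as
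in~\cite{lichtenbaum}. The sequence
$0\to\bZ\to\overline K^\times\to E(\overline K)\to0$ and Hilbert's Theorem~90
give an injection $\H^1(K,E)\to\H^2(K,\bZ)=\H^1(K,\bQ/\bZ)$, compatible with
finite extensions of $K$. If $\psi$ is the image of $C$, then its order is the
period of $C$, and $C$ has a point over $K(\psi)$.

In the nonsplit case, $E$ is the twist of a Tate curve by an unramified
quadratic extension $K'$, with residue field $\kappa'$ and involution $\sigma$.
The same sequence, twisted by the quadratic character, shows that $\sigma$
negates the character attached to $C_{K'}$. Let $\psi=\psi_0+e\cup\pi$ be the
$\ell$-primary part of this character. Then $\sigma\psi_0=-\psi_0$,
$\sigma e=-e$, and $\alpha_{K'}=(\psi,u)$ for some $u$. Since $\alpha_{K'}$ is
invariant, $2\alpha_{K'}=(\psi,u/\sigma u)$. Replacing $u$ by a power of
$u/\sigma u$, we may assume that $u$ is a unit with $\sigma u=u^{-1}$. Then
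$\alpha_{K'}=(\psi_0,u)-(e\cup u,\pi)$, which gives the formulas in (ii). As
$\chi$ has odd order, it is nonzero over $\kappa'$, so $e\neq0$. Hence
$\mu_\ell\subset\kappa'$, and $\mu_\ell\not\subset\kappa$ because $\sigma e=-e$.
\end{proof}

\subsection{Models and patching}\label{subsec:models}

Let $F$ be the function field of a curve over a $p$-adic field $k$, with
$p\neq\ell$. A \textbf{model} of $F$ is a regular, flat, projective
$\Oscr_k$-scheme $\Xscr$ with function field $F$. Given $\alpha\in\Br(F)$ of
order prime to $p$, there is a model on which the special fiber and the
ramification divisor of $\alpha$ together have strict normal
crossings~\cite{lipman,saltman-div}. Fix such a model.

For a closed point $P$ of $\Xscr$, let $R_P$ be the completed local ring, $F_P$
its fraction field, and $\kappa(P)$ its finite residue field. We call a
character of $F_P$ \textbf{constant} if it comes from $\kappa(P)$. Choose
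regular parameters $x,y$ so that the special fiber and the ramification divisor
lie in $xy=0$. If $\alpha$ is killed by a power $n$ of $\ell$, then
\begin{equation}\label{eq:form}
\alpha_{F_P}=(\theta_1,x)+(\theta_2,y)+(e\cup x,y),
\end{equation}
where the constant characters $\theta_i$ and the element $e\in W(\kappa(P))$ are
killed by $n$; compare~\cite{saltman-div}. Indeed, the residue along $y=0$ has
the form $\theta_2+e\cup x$. After subtracting the last two terms we have a
class ramified only along $x=0$. Its residue there is unramified at $P$,
because residues form a complex~\cite[\S1]{kato}; call it $\theta_1$. What
remains lies in $\Br(R_P)=\Br(\kappa(P))=0$.

\begin{lemma}\label{lem:points}
Let $\alpha\in\Br(F)$ be $\ell$-primary. A character $\psi$ of $F$ which splits
$\alpha$ over $F_P$ for every closed point $P$ of $\Xscr$ splits $\alpha$ over
$F$.
\end{lemma}

\begin{proof}
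Let $\Xscr'$ be a model of $F'=F(\psi)$ mapping to $\Xscr$. If a closed point
$Q$ lies over $P$, then $F'_Q$ contains $F_P(\psi)$, so $\alpha$ vanishes over
$F'_Q$. Hence the residue of $\alpha_{F'}$ along a prime divisor of $\Xscr'$
vanishes in every completion of the function field of that divisor at a closed
point. That field is either a global field or is already complete, so the
residue is zero. By purity $\alpha_{F'}\in\Br(\Xscr')$, and this group vanishes
by a theorem of Artin; see \cite[\S3]{grothendieck} and \cite{saltman-div}.
\end{proof}

Let $\Pscr$ be a finite set of closed points which meets every component of the
special fiber and contains all intersections of components. For a component
$\Gamma$, put $U=\Gamma\smallsetminus\Pscr$. Let $R_U$ be the $p$-adic
completion of the ring of functions in $F$ regular along $U$, and let $F_U$ be
its fraction field. For a closed point $P\in U$ we have $F_U\subset F_P$. For any
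closed point $P\in\Gamma$, the \textbf{branch} $F_{P,\Gamma}$ is the completion
of $F_P$ along $\Gamma$. It contains $F_U$, and its residue field is the
completion at $P$ of the global field $\kappa(\Gamma)$. We use the following
case of the Mayer--Vietoris sequence for torsors.

\begin{theorem}[Harbater--Hartmann--Krashen {\cite[\S3]{hhk}}]\label{thm:hhk}
Suppose given a character of $F_P$ for each $P\in\Pscr$ and a character of $F_U$
for each component $\Gamma$, and suppose that they agree over $F_{P,\Gamma}$
whenever $P\in\Pscr\cap\Gamma$. Then they are the restrictions of a character of
$F$.
\end{theorem}

\section{Proofs}\label{sec:proofs}

\subsection{Cyclic splitting fields}\label{subsec:cyclic}

Fix $n=\ell^r$ with $r\geq1$. Call a finite field $\bF_q$ \textbf{admissible} if
$n\mid q-1$ or $n^2\mid q^{\ell-1}-1$. If $m$ is the order of $q$ modulo $\ell$,
then $q^m-1$ and $q^{\ell-1}-1$ have the same $\ell$-adic valuation. So the
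second condition says that
\begin{equation}\label{eq:wieferich}
\text{every extension of $\bF_q$ which contains $\mu_\ell$ contains
$\mu_{n^2}$.}
\end{equation}

\begin{proposition}\label{prop:cyclic}
Let $\alpha\in\Br(F)[n]$ and let $\Xscr$ be as in Section~\ref{subsec:models}.
If the field of constants of every component of the special fiber is
admissible, then $\alpha$ is split by an $\ell$-primary character.
\end{proposition}

There are two ways to kill the residue $\chi_\Gamma$ of $\alpha$ along a
component $\Gamma$: by ramifying along $\Gamma$, or by extending its function
field. We use the first when $\mu_n\subset\kappa(\Gamma)$, and we then fix
$e_\Gamma\in W(\kappa(\Gamma))$ of order $n$. Otherwise we put $e_\Gamma=0$, and
the field of constants of $\Gamma$ satisfies~\eqref{eq:wieferich}. Call an
$\ell$-primary character $\psi$ of a branch $F_{P,\Gamma}$ \textbf{adapted} if
its ramification is $e_\Gamma$ and if, in case $e_\Gamma=0$, we have
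$n\psi=\chi_\Gamma$ over the branch.

\begin{lemma}\label{lem:node}
For every closed point $P$ there is an $\ell$-primary character $\psi_P$ of
$F_P$ which splits $\alpha$ and is adapted on every branch at $P$.
\end{lemma}

\begin{proof}
Choose $x,y$ as in~\eqref{eq:form}, with $y=0$ a component of the special fiber.
Write $e_y$ for the element attached to this component. Define $e_x$ likewise if
$x=0$ is a component of the special fiber, and put $e_x=e_y$ if it is not.

\emph{Case 1: $e_x$ and $e_y$ are nonzero.} Both have order $n$. In
\eqref{eq:form} we can write $e=je_x$ for a nonzero integer $j$, and
$\theta_1=e_x\cup u$ for a unit $u\in R_P$. Choose an $\ell$-primary constant
character $\rho$ with $j\rho=\theta_2-e_y\cup u$, and put
$$\psi_P=\rho+e_x\cup x+e_y\cup y.$$
This is adapted. Since $(\rho,u)\in\Br(R_P)=0$,
$$(\psi_P,y^ju^{-1})=(j\rho,y)+(je_x\cup x,y)+(e_x\cup u,x)+(e_y\cup u,y)
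=\alpha_{F_P}.$$

\emph{Case 2: one of $e_x,e_y$ is zero, and $\mu_\ell\subset\kappa(P)$.} We may
assume that $e_y=0$. By~\eqref{eq:wieferich} there is $e_0\in W(\kappa(P))$ of
order $n^2$. Write $\{g,h\}=(e_0\cup g,h)$, and let $u\in R_P$ lift a generator
of $\kappa(P)^\times$. Then \eqref{eq:form} takes the form
$$\alpha_{F_P}=n\gamma,\qquad\gamma=a\{u,x\}+b\{u,y\}+s\{x,y\},$$
for integers $a,b,s$ with $1\leq s\leq n$. Note that $\gcd(s,n^2)$ divides $n$.
The residues of $\alpha$ along $y=0$ and $x=0$ are $ne_0\cup u^bx^s$ and
$ne_0\cup u^ay^{-s}$.

Write $e_x=ce_0$ with $0\leq c<n^2$, so that $n\mid c$. Choose $a'$ with
$s(a'-a)\equiv bc\pmod{n^2}$, taking $a'=a$ if $c=0$. Put
$$g=u^bx^{n^2+s},\qquad h=u^{a'}x^cy^{n^2-s},\qquad\psi_P=e_0\cup(g+h).$$
Expanding gives
$$\{g,h\}=(bc-sa')\{u,x\}-bs\{u,y\}-s^2\{x,y\}=-s\gamma.$$
By~\eqref{eq:sum}, $\psi_P$ splits $s\gamma$, and hence its multiple
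$n\gamma=\alpha_{F_P}$. Along $y=0$ the valuation of $g$ is smaller than that of
$h$, so $\psi_P$ restricts to $e_0\cup u^bx^s$. Along $x=0$ the valuation of $h$
is the smaller one, so $\psi_P$ restricts to $e_0\cup u^{a'}y^{-s}+e_x\cup x$.
Both restrictions are adapted.

\emph{Case 3: $\mu_\ell\not\subset\kappa(P)$.} Here $W(\kappa(P))=0$, so
$e_x=e_y=e=0$. Let $\theta$ be a constant character of order $n$. Then
$\alpha_{F_P}=(\theta,w)$, where $w=x^ay^{-b}$ for some positive integers $a,b$.
Choose $\ell$-primary constant characters $\rho_0,\rho_\infty$ of order at least
$n$ with
$$n\rho_0=a\theta,\qquad n\rho_\infty=-b\theta.$$
Both are killed by $n^2$. We must pass from $\rho_0$ on one branch to
$\rho_\infty$ on the other.

Let $k'\subset F_P$ be the unramified extension of $k$ with residue field
$\kappa(P)$. The element $w$ has a zero along $x=0$ and a pole along $y=0$, so it
is transcendental over $k'$. Put $k''=k'(\mu_{n^2})$ and choose $e_0\in W(k'')$
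of order $n^2$. Every unramified character of $k''$ killed by $n^2$ is
$e_0\cup u$ for a unit $u$, and corestriction is bijective on $\H^1(-,\bZ/n^2)$
for an extension of finite fields. So there is $u\in\Oscr_{k''}^\times$ with
$\cores_{k''/k'}(e_0\cup u)=\rho_0-\rho_\infty$. Define a character of $k'(w)$ by
$$\Psi=\rho_\infty+\cores_{k''(w)/k'(w)}\Bigl(e_0\cup\frac{w-u}{w-1}\Bigr).$$
By Hensel's lemma, $\Psi$ equals $\rho_0$ over $\Oscr_{k'}[[w]]$ and
$\rho_\infty$ over $\Oscr_{k'}[[w^{-1}]]$.

We check that $\Psi$ splits $(\theta,w)$ over $k'(w)$, using
Lemma~\ref{lem:points} for the model $\bP^1_{\Oscr_{k'}}$. At a closed point
other than $0$ and $\infty$, the function $w$ is a unit and the class is already
trivial. At $0$ and $\infty$, the character $\theta$ is a multiple of $\Psi$,
since $\rho_0$ and $\rho_\infty$ have order at least $n$.

Let $\psi_P$ be the restriction of $\Psi$ to $F_P$. It splits $\alpha$. Again by
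Hensel's lemma, it restricts to $\rho_0$ along $x=0$ and to $\rho_\infty$ along
$y=0$, so it is adapted.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cyclic}]
For each component $\Gamma$ choose a uniformizer $\pi_\Gamma\in F$. Choose
$\Pscr$ as in Section~\ref{subsec:models}, so large that at each closed point of
$\Gamma\smallsetminus\Pscr$ the function $\pi_\Gamma$ is a local equation of
$\Gamma$ and $\alpha$ is ramified at most along $\Gamma$. For $P\in\Pscr$ take
$\psi_P$ from Lemma~\ref{lem:node}. On a branch $F_{P,\Gamma}$, the character
$\psi_P-e_\Gamma\cup\pi_\Gamma$ is unramified. It is therefore a character
$\varphi_{P,\Gamma}$ of the completion of $\kappa(\Gamma)$ at $P$.

We choose an $\ell$-primary character $\varphi_\Gamma$ of $\kappa(\Gamma)$
restricting to $\varphi_{P,\Gamma}$ for all $P\in\Pscr\cap\Gamma$, as follows. If
$e_\Gamma\neq0$, we use Lemma~\ref{lem:gw}(iii) to arrange that $\chi_\Gamma$ is
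locally trivial at each ramified place of $\varphi_\Gamma$ outside $\Pscr$. If
$e_\Gamma=0$, we arrange that $n\varphi_\Gamma=\chi_\Gamma$. To see that this is
possible, note that the ramification of $\chi_\Gamma$ at any place is killed by
$n$, hence is divisible by $n$ by~\eqref{eq:wieferich}. Unramified local
characters are divisible too. So $\chi_\Gamma=n\varphi$ for some $\varphi$ by
Lemma~\ref{lem:gw}(ii). The differences $\varphi_{P,\Gamma}-\varphi$ are killed
by $n$, and we correct $\varphi$ by Lemma~\ref{lem:gw}(i).

Now let $P\in\Gamma\smallsetminus\Pscr$ be a closed point, with regular
parameters $x,\pi_\Gamma$. By~\eqref{eq:form} we have
$\alpha_{F_P}=(\theta,\pi_\Gamma)$, where the constant character $\theta$ is the
restriction of $\chi_\Gamma$ at $P$. Write the restriction of $\varphi_\Gamma$ at
$P$ as $\rho+e\cup x$, with $\rho$ constant, and define a character of $F_P$ by
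$$\psi_P=\rho+e\cup x+e_\Gamma\cup\pi_\Gamma.$$
This splits $\alpha_{F_P}$ in each of the three possible cases.
\begin{itemize}
\item If $e_\Gamma=0$, then $n\psi_P=\theta$.
\item If $e_\Gamma\neq0$ and $e\neq0$, then $\theta=0$ by the choice of
$\varphi_\Gamma$.
\item If $e_\Gamma\neq0$ and $e=0$, write $\theta=e_\Gamma\cup u$ for a unit
$u\in R_P$. Then $(\psi_P,u^{-1})=(\theta,\pi_\Gamma)$.
\end{itemize}

Enlarge $\Pscr$ by the finitely many ramified places of the $\varphi_\Gamma$.
Then $\varphi_\Gamma$ is \'etale over $U=\Gamma\smallsetminus\Pscr$, so it lifts
uniquely to $R_U$. Put $\psi_U=\varphi_\Gamma+e_\Gamma\cup\pi_\Gamma$ over $F_U$.
By construction, $\psi_U$ agrees with $\psi_P$ over $F_{P,\Gamma}$ for
$P\in\Pscr\cap\Gamma$, and it restricts to $\psi_P$ for $P\in U$.
Theorem~\ref{thm:hhk} gives a character of $F$ restricting to $\psi_P$ at every
closed point, and so does its $\ell$-primary part. That part splits $\alpha$ by
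Lemma~\ref{lem:points}.
\end{proof}

\subsection{The obstruction}\label{subsec:obstruction}

Let $K$ be a complete discretely valued field of characteristic $0$, with
uniformizer $\pi$ and residue field $\kappa=\bF_q(t)$. Let $\ell^{h}$ be the
largest power of $\ell$ dividing $q-1$, and let $v$ be the place $t=0$. We show
that a splitting curve imposes the same condition as a cyclic splitting field,
whatever the reduction of its Jacobian.

\begin{lemma}\label{lem:phi}
Let $\alpha=\beta+(\chi,\pi)$ be $\ell$-primary with $\chi\neq0$. Suppose either
that $\alpha$ is cyclic, or that $\ell\geq11$ and $\alpha$ is split by a genus
$1$ curve. Then there is a group $\Phi=\langle\psi_1,\psi_2\rangle$ of
$\ell$-primary characters of $\kappa$ such that $\ell^h\psi_2=0$, the residue
$\chi$ lies in $\Phi$, and some element of $\Phi$ splits $\beta$ over
$\kappa_v$.
\end{lemma}

\begin{proof}
Extend $K$ to a complete field with the same uniformizer whose residue field is
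the perfect closure of $\kappa$. This changes neither the absolute Galois group
nor the $\ell$-primary Brauer group of the residue field, so we continue to view
cohomology classes as classes over $\kappa$. By Proposition~\ref{prop:local}
there are three cases.

If $\alpha$ is cyclic, write $\alpha=(\psi_0+e\cup\pi,u\pi^j)$, where the
character is $\ell$-primary and $u$ is a unit. Then $\beta=(\psi_0,u)$ and
$\chi=j\psi_0-e\cup u$. Since $W(\kappa)$ has order $\ell^h$, we can take
$\psi_1=\psi_0$ and $\psi_2=e\cup u$.

In case (ii) of Proposition~\ref{prop:local}, we have $\kappa'=\bF_{q^2}(t)$, and
$\sigma$ acts by $-1$ on $W(\kappa')$. Let $e_0$ generate this group. The
character $e_0\cup u$ is invariant under $\sigma$, so it comes from a unique
$\ell$-primary character $\psi_1$ of $\kappa$, and $\chi$ is a multiple of
$\psi_1$. The unramified characters of $\kappa'_v=\bF_{q^2}((t))$ are invariant
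under $\sigma$. Since $\sigma\psi_0=-\psi_0$, it follows that $\psi_0=je_0\cup t$
over $\kappa'_v$ for some $j$. Thus $\beta=-j(\psi_1,t)$ over $\kappa'_v$, and
hence over $\kappa_v$. Take $\psi_2=0$.

In case (iii), the curve $E_0/\mu_\ell$ has a rational point of order $\ell$,
and the quotient by that point is $E_0$. The fine moduli scheme $Y_1(\ell)$ over
$\bF_q$ has a smooth compactification~\cite{km}, of positive genus since
$\ell\geq11$. The perfect closure of $\kappa$ is a union of rational function
fields, so every point of $Y_1(\ell)$ over it is constant. Thus $E_0$ is defined
over $\bF_q$. Put
$$\Lambda=\Hom_{\bF_q}(\mu_N,E_0)=\Hom_\kappa(\mu_N,E_0),\qquad
\Phi=\{T^\vee Y_0: T\in\Lambda\}.$$
Then $\chi\in\Phi$. The group $\Lambda$ has at most two generators. If it
contains $(\bZ/\ell^j)^2$, then $E_0[\ell^j]\iso\mu_{\ell^j}^2$, and the Weil
pairing gives $\mu_{\ell^j}^{\otimes2}\iso\mu_{\ell^j}$, so $j\leq h$. Hence
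$\Lambda$, and with it $\Phi$, has generators of the required kind.

The residue field at $v$ is $\bF_q$. So over $\kappa_v$ we have $Y_0=Y_1+T_v(t)$
with $Y_1\in\H^1(\bF_q,E_0[N])$ and $T_v\in\Lambda$. Since $\Br(\bF_q)=0$,
formula~\eqref{eq:square} for $\kappa_v$ gives $\beta=2c(T_v^\vee Y_0,t)$ over
$\kappa_v$. This class is split by $T_v^\vee Y_0\in\Phi$.
\end{proof}

\begin{proposition}\label{prop:obstruction}
Let $n=\ell^r$ and suppose that $\bF_q$ is not admissible. There are characters
$\theta,\chi$ of $\kappa$, killed by $n$, such that
$\alpha=(\theta,t)+(\chi,\pi)$ is not cyclic. If $\ell\geq11$, then $\alpha$ is
not split by any genus $1$ curve.
\end{proposition}

\begin{proof}
We first choose a place $w\neq v$ and an integer $c$. Writing $\ell^H$ for the
order of $W(\kappa_w)$, we require
\begin{equation}\label{eq:ineq}
h<c\leq\min(r,H)\qquad\text{and}\qquad h+H-c<r.
\end{equation}
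If $h=0$, let $w$ have degree equal to the order of $q$ modulo $\ell$. Then
$1\leq H<2r$ because $\bF_q$ is not admissible, and $c=\min(r,H)$ works. If
$h>0$, then $h<r$ for the same reason. Let $w$ have degree $\ell^{r-h}$, so that
$H=r$, and take $c=r$.

By Lemma~\ref{lem:gw}(i) there is a character $\chi$ of order $\ell^c$ which is
trivial over $\kappa_v$ and whose ramification at $w$ has order $\ell^c$. Let
$\theta$ be a character of $\bF_q$ of order $n$. Then $\beta=(\theta,t)$ has
order $n$ over $\kappa_v$.

Suppose that $\Phi$ is as in Lemma~\ref{lem:phi}, and write
$\chi=i\psi_1+j\psi_2$. Since $\ell^h\psi_2=0$ and $c>h$, the ramification of
$i\psi_1$ at $w$ has order $\ell^c$. That of $\psi_1$ has order at most
$\ell^H$, so the $\ell$-adic valuation of $i$ is at most $H-c$. From
$\ell^h\chi=\ell^hi\psi_1$ we conclude that $\ell^{h+H-c}$ kills
$\Phi/\langle\chi\rangle$. As $\chi$ is trivial over $\kappa_v$, every element of
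$\Phi$ has order less than $n$ over $\kappa_v$, by~\eqref{eq:ineq}. None of them
can split $\beta$ there, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:a}}

\begin{proof}[Proof of Theorem~\ref{thm:a}]
Assume (3) and let $\alpha\in\Br(F)[n]$. To show that $\alpha$ is cyclic we may
treat its primary components separately, so let $n=\ell^r$. Choose $\Xscr$ as in
Section~\ref{subsec:models}, and let $\Gamma$ be a component of the special
fiber, with field of constants $\bF_q$. For every large prime $d$, there is a
closed point $P\in\Gamma$ with residue field $\bF_{q^d}$ lying on no other
component. A regular horizontal curve through $P$, transverse to $\Gamma$, is the
closure of a closed point $x\in X$ with $q_x=q^d$. So $\bF_{q^d}$ is admissible.
Taking $d$ prime to $\ell(\ell-1)$, we see that $\bF_q$ is admissible. By
Proposition~\ref{prop:cyclic}, $\alpha$ is cyclic. Thus (3) implies (2), and (2)
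implies (1) by Theorem~\ref{thm:b}, proved below.

Now suppose that (3) fails for $x$ and $\ell^r$. Choose a model on which the
closure of $x$ is regular, and blow up the closed point of that closure. The
exceptional curve defines a discrete valuation of $F$ with residue field
$\bF_{q_x}(t)$. Let $K$ be the completion, and choose a uniformizer $\pi$ and a
lift of $t$ in $F$. Take $\theta$ and $\chi$ from
Proposition~\ref{prop:obstruction}. By Lemma~\ref{lem:gw}(i), their lifts to $K$
are restrictions of characters of $F$ killed by $\ell^r$. So
$(\theta,t)+(\chi,\pi)$ is the restriction of a class in $\Br(F)[\ell^r]$. This
class is not cyclic, and for $\ell\geq11$ it is not split by a genus $1$ curve,
since either property would pass to $K$. Hence (2) fails, and so does (1) when
$\ell\geq 11$.
\end{proof}

If $\bF_p$ is admissible, so are its finite extensions. The first theorem of
the introduction is therefore the case $X=\bP^1_{\bQ_p}$ and $n=\ell$.

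\subsection{Proof of Theorem~\ref{thm:b}}

We recall the polygon construction, which is attributed to Artin; see
also~\cite[\S2]{aas}.

\begin{proof}[Proof of Theorem~\ref{thm:b}]
Let $A$ have degree $N\geq3$. It contains a $\bZ/N$-Galois algebra. Over
$\overline F$, the idempotents of this subalgebra give $N$ independent points
of $\SB(A)_{\overline F}\iso\bP^{N-1}$, indexed by $\bZ/N$ so that the Galois
group acts by translations. The union of the lines joining consecutive points
descends to a nodal curve $Z\subset\SB(A)$ of degree $N$ and arithmetic genus
$1$.

Over $\overline F$ we have $\H^1(Z,\Oscr(1))=0$, so the Euler sequence gives
$\H^1(Z,T_{\bP^{N-1}}|_Z)=0$. It follows that the normal bundle of $Z$ has no
$\H^1$ and that its sections surject onto the first-order deformations of the
nodes. Thus $[Z]$ is a smooth $F$-point of the Hilbert scheme, the component $V$
through it is geometrically irreducible, and a dense open subset of $V$
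parametrizes twisted elliptic normal curves. If $F$ is large, this open subset
has an $F$-point.

Now let $F=k(B)$ for a smooth projective curve $B$ over a large field $k$. Finite
extensions of large fields are large, so we may assume that $B$ is geometrically
connected. Over $\overline F$, every elliptic normal curve is projectively
equivalent to a Weierstrass curve embedded by $|N0_E|$. So $V_{\overline F}$ is
dominated by an open subset of $\PGL_N\times\mathbf{A}^2$, and it is rationally
connected. Let $\widetilde V$ be a projective resolution of $V_{\mathrm{red}}$
which is an isomorphism near $[Z]$. By resolution of singularities, it extends
to a projective family over $B$ whose total space is smooth over $k$. Hu's
theorem~\cite{hu} says that if $k$ is large, then a smooth projective separably
rationally connected $k(B)$-variety with such a model and with a rational point
has a Zariski dense set of rational points. So $\widetilde V(F)$ is dense, and
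$\SB(A)$ again contains a twisted elliptic normal curve.

Finally, every cyclic class is represented by a cyclic algebra $A$ of degree at
least $3$, and any curve in $\SB(A)$ splits $A$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:c}}

The idea is to add a class of large prime order which forces the Jacobian of any
splitting curve to be a Tate curve.

\begin{proof}[Proof of Theorem~\ref{thm:c}]
By primary decomposition and Theorem~\ref{thm:b}, (a) implies (b) and (a$'$)
implies (b$'$).

For the converses, fix a prime $d$ and a prime $\ell\geq11$ different from $d$.
Let $\kappa=\bQ(M_d\times M_d)^{\PGL_d}$ and let $D$ be the generic division
algebra of degree $d$ over $\kappa$. The field $\kappa$ lies in a purely
transcendental extension of $\bQ$. Hence $[\kappa(\mu_\ell):\kappa]=\ell-1>2$.
Since $X_1(\ell)$ has positive genus, we also have
$Y_1(\ell)(\kappa)=Y_1(\ell)(\bQ)$, and this set is empty by Mazur's
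theorem~\cite{mazur}. So no elliptic curve over $\kappa$ contains $\mu_\ell$.

Let $\chi$ be a character of $\bQ$ of order $\ell$; it remains nonzero over
$\kappa$. Over the large field $K=\kappa((t))$, let $A$ be the tensor product of
$D$ with the cyclic algebra $(\chi,t)$. Its degree $d\ell$ is squarefree. Suppose
that a genus $1$ curve $C$ splits $A$. Then $C$ splits both $D_K$ and $(\chi,t)$.
Apply Proposition~\ref{prop:local} to the second class. Cases (ii) and (iii) were
excluded above, so $C$ has a point over a cyclic extension $K'/K$ whose degree is
the period of $C$. The residue field $\kappa'$ of $K'$ is cyclic over $\kappa$,
and it splits $D$ because $\Br(\kappa')\to\Br(K')$ is injective. Thus the class
of $D$ is cyclic.

If $C$ is a twisted elliptic normal curve in $\SB(A)$, then its period divides
$d\ell$. The largest subextension of $\kappa'/\kappa$ of degree prime to $\ell$
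then has degree dividing $d$ and still splits $D$. So $D$ is a cyclic algebra.

In either case we have an equality $[D]=(\psi,u)$, with $d\psi=0$ in the second
case. It spreads out to a dense open subset of a variety with function field
$\kappa$. Since $D$ is versal~\cite[\S5]{serre}, every central simple algebra of
degree $d$ over a field of characteristic $0$ is its fiber at a point of that open
subset. Specializing the equality shows that (b$'$) implies (a$'$) and that (b)
implies (a).
\end{proof}

\end{document}
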